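\documentclass[11pt]{amsart}

\swapnumbers

\usepackage{amssymb,amsfonts}

\title{The Morava $E$-theory of periodic unstable spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\makeatletter
  \let\c@subsection\c@equation
\makeatother

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{exam}[subsection]{Example}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Fl}{Fl}
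\newcommand{\nul}{\mathrm{nul}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gn}{\mathbb{G}_n}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cE}[1]{E^{\vee}_{#1}}
\newcommand{\powser}[1]{[\![#1]\!]}
\newcommand{\ra}{\rightarrow}
\newcommand{\dfn}{\textbf}

\begin{document}

\begin{abstract}
We determine the completed Morava $E$-homology of the Bousfield--Kuhn
functor of an odd sphere, at every height and every prime. It is
concentrated in one parity, and is an explicit quotient of the ring
which classifies flags in the $p$-torsion of the Lubin--Tate formal
group. We deduce this from a vanishing theorem for modules over the
ring of power operations, proved by treating such modules as sheaves on
deformations of Frobenius.
\end{abstract}

\maketitle

\section{Introduction}

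This paper computes the Morava $E$-homology of the spectrum which
carries the $v_n$-periodic homotopy groups of an odd sphere, for every
height $n$ and every prime $p$. The answer extends to all heights the
fact that, as far as $K$-theory can tell, the $v_1$-periodic part of
$S^{2m+1}$ is a mod $p^m$ Moore spectrum.

\subsection{Periodic homotopy of spheres}

Let $\Phi$ be the Bousfield--Kuhn functor at height $n$
\cite{Bou01,Kuh08}. It takes pointed spaces to $T(n)$-local spectra,
and the $v_n$-periodic homotopy groups of $X$ are the homotopy groups of
$\Phi X$ with suitable coefficients. Let $E$ be the Morava $E$-theory of
the height $n$ Honda formal group over $\F_{p^n}$, and write
$\cE{*}Y=\pi_*L_{K(n)}(E\wedge Y)$. These groups, with their action of
the extended Morava stabilizer group $\Gn$, are the input to the descent
spectral sequence for $\pi_*L_{K(n)}Y$. For the stable sphere the input
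is just $E_*$. For unstable spheres, finding the input has been an open
problem above height $2$.

Behrens and Rezk \cite{BR20} constructed a spectral sequence with $n+1$
lines which converges to $\cE{*}\Phi S^{2m+1}$. Its $E_2$-term consists
of $\Ext$ groups over a ring of power operations. When $n\leq 2$, direct
calculation shows that only one of these lines is non-zero. We will
prove that this holds for every $n$, and identify the line.

\subsection{Description of the answer}

Let $G$ be the formal group of $E$, defined over $E_0=\pi_0E$. Let $A$
be the $E_0$-algebra which classifies flags of subgroup schemes
\[
0=H_0<H_1<\cdots<H_n=G[p],\qquad |H_i|=p^i.
\]
It is a regular local ring. A system of parameters is given by the
derivatives $b_i$ of the isogenies $G/H_{i-1}\ra G/H_i$, normalized so
that $b_1\cdots b_n=p$. For $0<i<n$, let $A_{\widehat{i}}\subset A$ be
the subring which classifies flags with $H_i$ left out. Define an
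$E_0$-module
\[
M_m = A\big/\bigl(b_n^mA+A_{\widehat{1}}+\cdots+A_{\widehat{n-1}}\bigr).
\]
The ideal $(b_n)$ does not depend on coordinates, so $\Gn$ acts on
$M_m$.

\begin{exam}
If $n=1$, then $A=\Z_p$ and $b_1=p$, so $M_m=\Z/p^m$. If $n=2$, then $A$
classifies subgroups of order $p$, and $M_m=A/(b_2^mA+E_0)$. In
particular $M_1$ is free of rank $p-1$ over $E_0/p$. These are the known
values of the $E$-homology of $\Phi S^{2m+1}$ at heights $1$ and $2$.
\end{exam}

\begin{thma}
Let $p$ be any prime, $n\geq1$, and $m\geq0$. Then
$\cE{i}\Phi S^{2m+1}=0$ unless $i\equiv n+1 \bmod 2$, and there is a
$\Gn$-equivariant isomorphism of $E_0$-modules
\[
\cE{2m+1-n}\Phi S^{2m+1}\approx M_m.
\]
\end{thma}

We prove Theorem A in \S\ref{sec:spheres}, and draw three consequences
there. For odd $p$, the identity map of $\Phi S^{2m+1}$ has order exactly
$p^m$, so that the Cohen--Moore--Neisendorfer bound is attained at every
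height. The parity statement extends to $SU(r)$ and $Sp(r)$. Finally, for
odd $p$ with $2p-2>n^2$, each homotopy group of $L_{K(n)}\Phi S^{2m+1}$
is a single continuous cohomology group of $\Gn$, with coefficients in a
twist of $M_m$.

\subsection{Interpretation in terms of power operations}

Our method comes from Rezk's paper on the congruence criterion
\cite{Rez09}. He shows that modules over the ring $\Gamma$ of additive
power operations are sheaves on the category of deformations of
Frobenius. He also shows that the remaining structure on a torsion free
algebra is governed by one locus, along which the universal isogeny of
degree $p$ is the Frobenius itself.

That locus is a divisor. If $A[1]$ classifies subgroups $H<G$ of order
$p$, it is cut out by the derivative $b\in A[1]$ of $G\ra G/H$; see
\eqref{rem:frobenius-divisor}. Let $s,t\colon E_0\ra A[1]$ classify $G$
and $G/H$. Say that a $\Gamma$-module $M$ is \dfn{nonsingular} if it is
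finite free over $E_0$, and its structure map $t^*M\ra s^*M$ is
invertible away from the Frobenius divisor, that is, over $A[1][1/b]$.
The basic example is $\omega^m=\tilde{E}^0S^{2m}$, whose structure map is
multiplication by $b^m$. Let $\nul$ denote $E_0$, with all operations of
positive degree acting by zero.

\begin{thmb}
If $M$ is a nonsingular $\Gamma$-module, then $\Ext^i_\Gamma(M,\nul)=0$
for $i\neq n$. The $E_0$-module $\Ext^n_\Gamma(M,\nul)$ is finitely
generated, and is killed by a power of $p$.
\end{thmb}

The proof, which is completed in \S\ref{sec:vanishing}, treats the
Frobenius divisor and its complement separately. Along the divisor, the
congruence with Frobenius gives the leading terms of all the flag rings.
This lets us compute $\Ext$ by a complex of free $E_0$-modules of length
$n$. Away from the divisor isogenies are \'etale, and each \'etale
quotient of $G[p]$ raises the connectivity of this complex by one. At a
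point of $\Spec E_0$ where $G$ has height $t$, the connectivity is
therefore $n-t$. Such a point has codimension at least $t$, which is
just enough to force exactness.

\subsection{Comparison of heights}

The same argument describes $M_m$ along each stratum of Lubin--Tate
space. Write $u_0=p$ and $u_n=1$, and for $0<i<n$ let $u_i$ be the
coefficient of $x^{p^i}$ in the $p$-series of $G$. Put
\[
I_t=(u_0,\dots,u_{t-1}),\qquad r_t=\prod_{j=t}^{n-1}(p^j-1).
\]
Say that a prime of $E_0$ has \dfn{type $t$} if it contains $I_t$ but not
$u_t$. A local $E_0$-algebra has type $t$ if the preimage of its maximal
ideal does.

\begin{thmc}
Let $m\geq1$.
\begin{enumerate}
\item Let $R$ be a complete Noetherian local $E_0$-algebra of type
$t\geq1$, with algebraically closed residue field. Then
$M_m\otimes_{E_0}R$ is a direct sum of $r_t$ copies of the base change to
$R$ of the module $M_m$ for height $t$. The base change is along the map
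which classifies the identity component of $G[p^\infty]_R$.
\item The annihilator of $M_m$ is $(p^m)$.
\item The associated primes of $M_m$ are the ideals $I_t$, with
$1\leq t\leq n$, for which $1+p+\cdots+p^{t-1}\leq m$.
\end{enumerate}
\end{thmc}

We prove this in \S\ref{sec:modules}.

\subsection{The work of Behrens, Rezk, Wang, and Zhu}

At height $1$ the periodic homotopy groups of spheres are due to Mahowald
\cite{Mah82} and Thompson \cite{Tho90}. Bousfield \cite{Bou99} recast and
extended their results in terms of the Adams operation $\psi^p$. At all
heights, Arone and Mahowald \cite{AM99} showed that the Goodwillie tower
of an odd sphere has only $n+1$ layers which are non-trivial in
$v_n$-periodic homotopy. Behrens and Rezk \cite{BR20} identified the
$E$-homology of this tower with a Koszul complex, and related that
complex to isogenies of formal groups.

At height $2$, Rezk computed the cohomology of the Koszul complex
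\cite{Rez13}, and Zhu gave explicit presentations of the resulting
modules \cite{Zhu18}. Wang computed $\pi_*L_{K(2)}\Phi S^3$ for $p\geq5$
\cite{Wan15}. These calculations use the explicit form of the height $2$
isogeny correspondence. Zhu mentions the pattern at higher heights as a
subject of continuing work in \cite[\S1.3]{Zhu19}. To my knowledge,
neither the $E_2$-term nor the collapse of the spectral sequence has been
determined before for any $n\geq3$.

Several of our tools are borrowed. Complexes built from chains of
subgroup schemes appear in \cite{Rez12a,BR20}, and we use Rezk's theorem
that $\Gamma$ is Koszul \cite{Rez12b}. The regularity argument of
\S\ref{sec:flags} goes back to Drinfeld \cite{Dri74}; see also
\cite{Str97}. The argument of \S\ref{sec:etale} adapts to group schemes
the inductive proof of the Solomon--Tits theorem, as in \cite{Qui73}.
Schlank and Stapleton \cite{SS15} also study subgroups of $G$ by passing
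to strata where $G[p^\infty]$ has an \'etale part. The last step is the
acyclicity lemma of Peskine and Szpiro \cite{PS73}.

\subsection{What is not computed}

We do not evaluate the cohomology of $\Gn$ with coefficients in $M_m$.
Also, $E$-homology sees only $L_{K(n)}\Phi X$. Apart from the statement
about the order of the identity map, we learn nothing about the
difference between this spectrum and $\Phi X$.

\section{Power operations and chains of subgroups}
\label{sec:chains}

\subsection{Conventions}

Until \S\ref{sec:spheres}, we allow $G$ to be the universal deformation
of any height $n$ formal group $G_0$ over a perfect field $k$ of
characteristic $p$. Thus $E_0$ is a complete regular local ring with
parameters $u_0,\dots,u_{n-1}$. A \dfn{subgroup} always means a closed
subgroup scheme which is finite and locally free over the base. We write
$H'<H$ for an inclusion which is proper on every fiber.

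We regard $G[p]$ as a finite flat group scheme of order $p^n$ over
$\Spec E_0$, so that it can be pulled back to any $E_0$-algebra. At a
prime of type $t$ its identity component has order $p^t$, since the
$p$-series is congruent to $u_tx^{p^t}+\cdots$ modulo $I_t$.

\subsection{$\Gamma$-modules as sheaves}
\label{subsec:sheaves}

We need the following facts from \cite[\S\S6, 11, 12]{Rez09}, which rest
on Strickland's theorems \cite{Str97,Str98}.
\begin{enumerate}
\item[(a)] The ring $\Gamma=\bigoplus_{r\geq0}\Gamma[r]$ is graded, with
$\Gamma[0]=E_0$. Each $\Gamma[r]$ is finite free as a right $E_0$-module.
Its dual $A[r]$ is the ring which classifies subgroups $H$ of $G$ of
order $p^r$, and its rank is the number of subgroups of that order in
$(\Q_p/\Z_p)^n$. The other $E_0$-module structure on $A[r]$ comes from
the map which classifies $G/H$. Multiplication in $\Gamma$ is dual to
composition of isogenies.
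\item[(b)] A right $\Gamma$-module $M$ amounts to a module $M(F)$ for
each deformation $F$ of $G_0$, together with a map $M(F')\ra M(F)$ for
each deformation $F\ra F'$ of a power of Frobenius, compatibly with
composition and base change. The module $\omega=\tilde{E}^0S^2$
corresponds to the sheaf of invariant differentials.
\end{enumerate}

For the rest of this section, let $M$ be a $\Gamma$-module which is
finite free over $E_0$. For a subgroup $H$ of $G$, write $\cM(H)$ for the
linear dual of $M(G/H)$. An inclusion $H'\subseteq H$ gives a
\dfn{transition map}
\[
\tau\colon \cM(H')\ra \cM(H),
\]
and these maps are compatible with composition.

\subsection{The cobar complex}

A \dfn{chain} of length $j$ is a sequence of subgroups
$\sigma=(H_1<\cdots<H_j)$ with $0<H_1$. We set $H_0=0$. A
\dfn{$j$-cochain} $c$ is a section of $\cM(H_j)$ over the scheme of
chains of length $j$. Equivalently, it is a rule which assigns to each
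chain an element $c(\sigma)\in\cM(H_j)$, naturally in the base ring. The
cochains form a complex $C$, with differential
\begin{equation}\label{eq:differential}
(dc)(\sigma)=\sum_{i=1}^{j+1}(-1)^i\,c(\sigma\smallsetminus H_i),
\qquad \sigma=(H_1<\cdots<H_{j+1}).
\end{equation}
Here the last term is carried from $\cM(H_j)$ to $\cM(H_{j+1})$ by
$\tau$.

\begin{prop}\label{prop:cobar}
There is a natural isomorphism $\Ext^*_\Gamma(M,\nul)\approx H^*C$.
\end{prop}
\begin{proof}
Let $\bar\Gamma=\bigoplus_{r>0}\Gamma[r]$. By (a), the normalized bar
resolution $M\otimes\bar\Gamma^{\otimes j}\otimes\Gamma$, with tensor
products over $E_0$, is a projective resolution of $M$. Applying
$\Hom_\Gamma(-,\nul)$ gives the product of the modules
\[
\Hom_{E_0}(M\otimes\Gamma[r_j]\otimes\cdots\otimes\Gamma[r_1],E_0),
\qquad r_1,\dots,r_j>0.
\]
By (a) and (b), this is the module of sections of $\cM(H_j)$ over the
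scheme of chains with $|H_i/H_{i-1}|=p^{r_i}$. The inner faces of the bar
construction leave out one of $H_1,\dots,H_{j-1}$. The face given by the
action on $M$ leaves out $H_j$, and the face given by the action on
$\nul$ is zero.
\end{proof}

\subsection{The Koszul property}
\label{subsec:koszul}

The \dfn{weight} of a chain is the integer $w$ such that its last member
has order $p^w$. Cochains supported in weights $\geq w$ form a
subcomplex, and $C$ is complete for this filtration. The graded piece
$\gr^wC$ is a complex of finite free $E_0$-modules in degrees $\leq w$.
It is a direct sum of copies of the dual of $B[w]$, the weight $w$ part
of the normalized bar complex $\bar\Gamma^{\otimes\bullet}$.

Rezk's theorem that $\Gamma$ is Koszul \cite{Rez12b} says that $B[w]$ has
homology only in its top degree $w$. A bounded complex of finite free
modules with this property splits. Therefore $\gr^wC$ has cohomology only
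in degree $w$, and $H^w(\gr^wC)$ is free.

\section{Flags and the Frobenius congruence}
\label{sec:flags}

In this section we show that $C$ can be replaced by the complex of
cochains on chains inside $G[p]$.

\subsection{Flag rings}

Write $[n]=\{1,\dots,n\}$. For $S\subseteq[n]$, consider the functor on
$E_0$-algebras whose points are increasing families $(H_s)_{s\in S}$ of
subgroups of $G[p]$, with $|H_s|=p^s$. It is represented by a closed
subscheme of a product of Grassmannians.

Over a field extension of $k$, the only subgroup of $G_0$ of order $p^s$
is the kernel of the $s$th power of Frobenius. So this projective
$E_0$-scheme has one point in its closed fiber, and is therefore finite.
Thus it is the spectrum of a finite local $E_0$-algebra $A_S$ with
residue field $k$. At the geometric generic point of $\Spec E_0$ the
group $G[p]$ becomes $(\Z/p)^n$, so the generic rank of $A_S$ is the
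number of flags of the same shape in $\F_p^n$. We have
$A_\varnothing=E_0$, $A_{S\cup\{n\}}=A_S$, and $A_{[n]}=A$.

For $0<s<n$, choose a coordinate on $G/H_s$ over $A_{\{s\}}$. Identify
$G/H_n$ with $G$ by multiplication by $p$. For $s<s'$ in $S\cup\{0,n\}$,
the isogeny $G/H_s\ra G/H_{s'}$ is then a power series
$f_{s,s'}\in A_S\powser{x}$, and $f_{0,n}$ is the $p$-series. Put
\[
f_i=f_{i-1,i},\qquad b_i=f_i'(0),\qquad\text{so that}\quad
b_1\cdots b_n=p.
\]
The cotangent space of $H_{s'}/H_s$ along the identity is
$A_S/(f_{s,s'}'(0))$. In particular, $H_i/H_{i-1}$ is \'etale exactly
where $b_i$ is invertible.

\begin{lemma}\label{lemma:congruence}
Let $f$ be an isogeny of degree $p^d$ between formal group laws over a
complete local $\F_p$-algebra. If the coefficients of
$x,x^p,\dots,x^{p^{d-1}}$ in $f$ vanish, then $f(x)=h(x^{p^d})$ for an
invertible power series $h$.
\end{lemma}
\begin{proof}
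If $f'(0)=0$, then $f$ kills invariant differentials, so $f'=0$. Thus
$f(x)=g(x^p)$, where $g$ is an isogeny of degree $p^{d-1}$ out of the
Frobenius twist of the source. Now use induction on $d$.
\end{proof}

\begin{rem}\label{rem:frobenius-divisor}
A subgroup of order $p$ is killed by $p$, so $A[1]=A_{\{1\}}$, and
$b=b_1$ divides $p$ in this ring. By \eqref{lemma:congruence}, $b$
vanishes exactly when $p=0$ and $H_1$ is the kernel of Frobenius. So
$A[1]/(b)\approx E_0/p$. This quotient map is the one which defines the
congruence condition in \cite{Rez09}.
\end{rem}

\subsection{Parameters}

Fix $S\subseteq[n]$. Each $i\in[n]$ satisfies $s<i\leq s'$ for a unique
pair of consecutive elements $s<s'$ of $S\cup\{0,n\}$. Let $y_i\in A_S$
be the coefficient of $x^{p^{i-s-1}}$ in $f_{s,s'}$. When $S=[n]$ we have
$y_i=b_i$.

\begin{prop}\label{prop:regular}
The ring $A_S$ is regular of dimension $n$, with parameters
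$y_1,\dots,y_n$. It is a free $E_0$-module.
\end{prop}
\begin{proof}
The $y_i$ vanish at the closed point. Let $R=A_S/(y_1,\dots,y_n)$. The
derivative of each $f_{s,s'}$ at $0$ vanishes in $R$, so $p=0$ in $R$. By
\eqref{lemma:congruence}, over $R$ each $f_{0,s}$ is an invertible series
in $x^{p^s}$. Taking $s=n$ shows that $u_0,\dots,u_{n-1}$ vanish in $R$.
Taking $s\in S$ shows that the flag over $R$ consists of Frobenius
kernels. Thus $A_S\ra R$ factors through the residue field, and the $y_i$
generate the maximal ideal.

Since $A_S$ is finite over $E_0$ with non-zero generic rank, it has
dimension $n$, and so it is regular. It is free over $E_0$ by the
Auslander--Buchsbaum formula.
\end{proof}

\subsection{Initial forms}

Filter $A$ by powers of its maximal ideal, with order function $\ord$.
The associated graded ring is $k[b_1,\dots,b_n]$. For an exponent vector
$e=(e_1,\dots,e_n)$, let
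\[
D(e)=\{\,i<n\mid e_i>e_{i+1}\,\}.
\]

\begin{prop}\label{prop:initial}
The map $A_S\ra A$ is injective, and $A_S$ is complete for the induced
filtration. Its associated graded is spanned by the monomials $b^e$ with
$D(e)\subseteq S$.
\end{prop}
\begin{proof}
By \eqref{lemma:congruence}, $f_i$ is congruent modulo $b_i$ to an
invertible series in $x^p$. So over $A$ we can write
\[
f_i(x)=b_i\,g_i(x)+h_i(x^p),\qquad g_i(x)=x+\cdots,\quad
h_i(x)=\epsilon_ix+\cdots,
\]
where $\epsilon_i$ is a unit.

Given a real number $\lambda>0$, define a valuation on $A\powser{x}$ by
$\nu(\sum a_jx^j)=\min_j(\ord a_j+j\lambda)$. Its associated graded ring
is $k[b_1,\dots,b_n,x]$. Let $z\in xA\powser{x}$ have initial form
$\bar z$. Comparing the two terms above, we find that $f_i(z)$ has
initial form
\[
\bar\epsilon_i\,\bar z^{\,p}\quad\text{if }\nu(z)<\tfrac{1}{p-1},
\qquad\qquad
b_i\,\bar z\quad\text{if }\nu(z)>\tfrac{1}{p-1}.
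\]

Let $s<i\leq s'$ be as in the definition of $y_i$, put $j=i-s-1$, and
choose $\lambda$ with $p^{j-1}\lambda<1/(p-1)<p^j\lambda$. When we
evaluate $f_{s,s'}=f_{s'}\circ\cdots\circ f_{s+1}$ on $x$, the first $j$
factors fall under the first case, and the others fall under the second.
Hence $f_{s,s'}$ has initial form $c\,b_i\cdots b_{s'}\,x^{p^j}$ with
$c\in k^\times$. It follows that $y_i$ has initial form
$c\,b_i\cdots b_{s'}$ in $A$.

The monomials $y^a$ therefore have initial forms which are unit multiples
of distinct monomials $b^e$. The vectors $e$ which occur are those which
are weakly increasing on each interval $(s,s']$, that is, those with
$D(e)\subseteq S$. Every element of $A_S$ is a convergent sum
$\sum_a [c_a]\,y^a$ with Teichm\"uller coefficients, and all three
assertions follow.
\end{proof}

\subsection{The complex $K$}

Let $M$ be a $\Gamma$-module which is finite free over $E_0$. Let $K$ be
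the complex of cochains on chains contained in $G[p]$, with differential
\eqref{eq:differential}. Thus
\[
K^j=\bigoplus_{|S|=j}\cM(H_{\max S})\otimes A_S,
\]
where $\max\varnothing=0$, and the tensor product is over
$A_{\{\max S\}}$, or over $E_0$ if $S$ is empty. By \eqref{prop:regular},
$K$ is a complex of finite free $E_0$-modules in degrees $0$ through $n$.

\begin{prop}\label{prop:reduction}
The restriction map $C\ra K$ is a quasi-isomorphism. Therefore
$\Ext^*_\Gamma(M,\nul)\approx H^*K$.
\end{prop}
\begin{proof}
Both complexes are complete for the weight filtration, so it is enough to
treat $\gr^wC\ra\gr^wK$. This map is surjective, being restriction to a
closed subscheme. It is an isomorphism for $w=0$, so let $w\geq1$.

We first show that $\gr^wK$ has cohomology only in degree $w$. It is zero
if $w>n$. Otherwise $\cM(H_w)$ is free over $A_{\{w\}}$, and so $\gr^wK$
is a direct sum of copies of the complex with terms $A_S$, for
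$w\in S\subseteq[w]$, whose differential is an alternating sum of
inclusions. Filter this complex as in \eqref{prop:initial}. The
associated graded is a direct sum over exponent vectors $e$. The summand
for $e$ has one basis element, in degree $|S|$, for each $S$ such that
\[
D(e)\cup\{w\}\subseteq S\subseteq[w].
\]
If this summand is non-zero, it is a shift of the augmented cochain
complex of the simplex with vertex set $[w-1]\smallsetminus D(e)$. So it
is acyclic unless that set is empty, in which case it lies in degree $w$.
By completeness, $H^i(\gr^wK)=0$ for $i<w$.

By \S\ref{subsec:koszul}, it remains to show that the surjection
$H^w(\gr^wC)\ra H^w(\gr^wK)$ is injective. Its source is free over the
domain $E_0$, so it suffices to compare generic ranks, which we can do
using Euler characteristics. Let $\mu$ be the M\"obius function of the
lattice of finite subgroups of $(\Q_p/\Z_p)^n$. Counting chains, we see
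that the Euler characteristic of $\gr^wC$ is the rank of $M$ times
$\sum\mu(0,H)$, summed over subgroups $H$ of order $p^w$. For $\gr^wK$ we
get the same sum, restricted to those $H$ which are killed by $p$. The
two agree, because $\mu(0,H)=0$ unless $H$ is generated by its subgroups
of order $p$.
\end{proof}

\section{\'Etale quotients}
\label{sec:etale}

In this section $M$ is a nonsingular $\Gamma$-module, and $R$ is a local
$E_0$-algebra. We do not assume that $E_0\ra R$ is a local homomorphism.

\subsection{Cochains on a subgroup}

Let $N$ be a subgroup of $G[p]_R$. Chains contained in $N$ form a closed
subscheme of $\coprod_S\Spec(A_S\otimes_{E_0}R)$, to which we can
restrict the sheaves $\cM(H_j)$ and their transition maps. We obtain a
complex $K(N)$ of $R$-modules, with $K(G[p]_R)=K\otimes_{E_0}R$.

Nonsingularity will be used in the following form. \emph{If $H'\subset H$
are subgroups of $G[p]$ over an $E_0$-algebra, and $H/H'$ is \'etale of
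order $p$, then $\tau\colon\cM(H')\ra\cM(H)$ is an isomorphism.} Indeed,
suppose $|H|=p^i$. Over $A_{\{i-1,i\}}$ (read as $A_{\{1\}}$ if $i=1$),
the map $\tau$ is dual to a base change of $t^*M\ra s^*M$, under which
$b$ goes to a unit multiple of $b_i$. And $b_i$ is invertible wherever
$H/H'$ is \'etale.

\begin{prop}\label{prop:etale-step}
Let $\chi\colon N\ra\Z/p$ be a surjection onto the constant group scheme,
with kernel $N'$. Then $K(N)$ is quasi-isomorphic to
$Q\otimes_RK(N')[-1]$, where $Q$ is a free $R$-module of rank $|N'|-1$.
\end{prop}
\begin{proof}
Let $L=\chi^{-1}(1)$. This is an $N'$-torsor, so $R\ra\cO(L)$ is a split
injection, and its cokernel $Q$ is free of rank $|N'|-1$.

For a subgroup $H$ of $N$ over an $R$-algebra, write $H'=H\cap N'$. This
is open and closed in $H$, so it is again a subgroup. The base splits
into two open and closed parts. On one of them $H=H'$, and we call $H$
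\dfn{inner}. On the other $\chi$ identifies $H/H'$ with $\Z/p$, and we
call $H$ \dfn{outer}. In both cases $\tau\colon\cM(H')\ra\cM(H)$ is an
isomorphism. In a chain, the inner members come before the outer ones.

We sort chains into three kinds:
\begin{enumerate}
\item[(I)] all members are inner, which includes the empty chain;
\item[(II)] the first member is outer of order $p$;
\item[(III)] there is an outer member, and the first one has order
greater than $p$.
\end{enumerate}
Every case distinction in this proof depends only on the orders of
subgroups and on whether they are inner or outer. These are open and
closed conditions, so cochains may be defined case by case.

The cochains supported on kind II form a subcomplex $K_{\mathrm{II}}$,
since an outer subgroup of order $p$ must be the first member of any
chain which contains it. Those supported on kinds II and III also form a
subcomplex, with quotient $K(N')$. So we have an exact sequence
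\begin{equation}\label{eq:three-kinds}
0\ra K_{\mathrm{III}}\ra K(N)/K_{\mathrm{II}}\ra K(N')\ra0.
\end{equation}

\textit{The complex $K_{\mathrm{III}}$ is acyclic.} Let $\sigma$ be of
kind III, with first outer member $H_j$. Then $H_j'\neq0$, and $H_j'$
contains all the inner members. If $H_{j-1}=H_j'$, call this member
\dfn{marked}. Let $a(\sigma)$ be the number of outer members plus the
number of unmarked members, so that an outer member is counted twice.

Consider the faces of $\sigma$ which are again of kind III. Deleting the
marked member leaves $a$ unchanged. Deleting another inner member lowers
$a$ by one. Deleting an outer member lowers $a$ by at least one, since at
most one member can lose its mark. Thus $a$ defines a finite filtration
of $K_{\mathrm{III}}$. On the associated graded, the differential is, up
to sign, pullback along the map which deletes the marked member. This map
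is an isomorphism from the scheme of chains with a marked member to the
scheme of chains without one; its inverse inserts $H_j'$. It does not
change the last member, so it preserves the coefficients. Hence the
associated graded is acyclic, and so is $K_{\mathrm{III}}$.

\textit{The complex $K_{\mathrm{II}}$.} Since $N$ is killed by $p$, an
outer subgroup $H_1$ of order $p$ is the same thing as a point of $L$. It
splits $N$ as $H_1\times N'$, and a subgroup $H$ which contains it is
$H_1\times H'$. So a chain $(H_1<\cdots<H_j)$ of kind II amounts to a
point of $L$ together with the chain $(H_2'<\cdots<H_j')$ in $N'$. Using
$\tau$ to identify coefficients, we get
\[
K_{\mathrm{II}}^j\approx\cO(L)\otimes_RK^{j-1}(N').
\]
The face which deletes $H_1$ is not of kind II. The differential of
$K_{\mathrm{II}}$ is therefore $-1\otimes d$.

\textit{A section.} For $c\in K^j(N')$, define $\rho c\in K^j(N)$ by
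\[
(\rho c)(H_1<\cdots<H_j)=\tau\bigl(c(H_1'<\cdots<H_j')\bigr)
\]
if $0<H_1'<\cdots<H_j'$, and by $0$ otherwise. We compare $d\rho c$ with
$\rho dc$ on a chain $\sigma$.

If $\sigma$ is of kind I, or of kind III with no marked member, then
intersecting with $N'$ takes $\sigma$ and its faces to chains, and the
two values agree. If $\sigma$ has a marked member $H_{i-1}=H_i'$, then
$(\rho dc)(\sigma)=0$. In $(d\rho c)(\sigma)$, the faces which delete
$H_{i-1}$ and $H_i$ cancel, and the others contribute zero. If $\sigma$
is of kind II, then $(\rho dc)(\sigma)=0$, while in $(d\rho c)(\sigma)$
only the face which deletes $H_1$ contributes. We conclude that
\[
d\rho c-\rho dc=-1\otimes c\ \in\ \cO(L)\otimes_RK^j(N')\approx
K^{j+1}_{\mathrm{II}}.
\]

It follows that $Y=\rho K(N')\oplus K_{\mathrm{II}}$ is a subcomplex of
$K(N)$, and that $Y/K_{\mathrm{II}}$ splits \eqref{eq:three-kinds}. So
$K(N)/Y\approx K_{\mathrm{III}}$, and $Y\ra K(N)$ is a quasi-isomorphism.
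The formula above also identifies $Y$ with the homotopy fiber of the unit
map $K(N')\ra\cO(L)\otimes_RK(N')$. This map is injective with cokernel
$Q\otimes_RK(N')$, which proves the proposition.
\end{proof}

\begin{cor}\label{cor:stratum}
Let $R$ be a strictly henselian local $E_0$-algebra of type $t$, where
$0\leq t\leq n$, and let $N^0$ be the identity component of $G[p]_R$.
Then $K\otimes_{E_0}R$ is quasi-isomorphic to a direct sum of $r_t$
copies of $K(N^0)[-(n-t)]$.
\end{cor}
\begin{proof}
The quotient $G[p]_R/N^0$ is the constant group $(\Z/p)^{n-t}$. Pulling
back a complete flag in it gives subgroups
$N^0=N_t<N_{t+1}<\cdots<N_n=G[p]_R$, with $|N_j|=p^j$ and
$N_{j+1}/N_j\approx\Z/p$. Apply \eqref{prop:etale-step} to each step.
\end{proof}

Note that $r_0=0$, so that $K\otimes_{E_0}R$ is acyclic when $t=0$.

\section{Proof of the vanishing theorem}
\label{sec:vanishing}

\subsection{The acyclicity lemma}

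We use the following form of the lemma of Peskine and Szpiro. Write
$\kappa(\fp)$ for the residue field of a prime $\fp$, and $\hgt\fp$ for
its codimension.

\begin{lemma}\label{lemma:acyclicity}
Let $F$ be a bounded complex of finite free modules over a regular
Noetherian ring, with $F^i=0$ for $i>n$. Suppose that
$H^i(F\otimes\kappa(\fp))=0$ for all primes $\fp$ and all $i<n-\hgt\fp$.
Then $H^iF=0$ for $i\neq n$. Furthermore, $\fp$ is an associated prime of
$H^nF$ if and only if $H^{n-\hgt\fp}(F\otimes\kappa(\fp))\neq0$.
\end{lemma}
\begin{proof}
Let $i$ be least such that $H^iF\neq0$. Let $\fp$ be an associated prime
of $H^iF$, and put $d=\hgt\fp$. The local cohomology group
$H^i_\fp(F_\fp)=H^0_\fp(H^iF_\fp)$ is non-zero. On the other hand, by
hypothesis a minimal model of $F_\fp$ consists of free modules in degrees
$\geq n-d$, and a free module has local cohomology only in degree $d$. So
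$H^j_\fp(F_\fp)=0$ for $j<n$, and hence $i=n$.

Thus $F$ is a free resolution of $H^nF$. By the Auslander--Buchsbaum
formula, a prime $\fp$ of codimension $d$ is associated to $H^nF$ exactly
when $\Tor_d(H^nF,\kappa(\fp))=H^{n-d}(F\otimes\kappa(\fp))$ is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \eqref{prop:reduction}, the $\Ext$ groups are the cohomology of $K$.
Let $\fp$ be a prime of type $t$, and apply \eqref{cor:stratum} to an
algebraic closure of $\kappa(\fp)$. Since $K(N^0)$ lies in non-negative
degrees, we get
\begin{equation}\label{eq:fiber-vanishing}
H^i(K\otimes\kappa(\fp))=0\qquad\text{for }i<n-t.
\end{equation}
Since $\fp\supseteq I_t$, we have $\hgt\fp\geq t$. So
\eqref{lemma:acyclicity} applies, and $H^iK=0$ for $i\neq n$.

The module $H^nK$ is finitely generated. Its fiber at a prime of type $0$
is zero, because $r_0=0$. So it is supported on $p=0$, and is killed by a
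power of $p$.
\end{proof}

\section{The modules $M_m$}
\label{sec:modules}

From now on we take $M=\omega^m$. Then $\cM(H)$ is the $m$th power of the
Lie algebra of $G/H$, and a transition map is the $m$th power of the
derivative of an isogeny. So $\omega^m$ is nonsingular.

\subsection{The top cohomology}

Let $N$ be a subgroup of $G[p]_R$ of order $p^t$, with $R$ local and
$t\geq1$. Let $\Fl(N)$ be the scheme of complete flags
$H_1<\cdots<H_t=N$, and for $0<i<t$ let $\Fl_{\widehat{i}}(N)$ be the
scheme of flags with $H_i$ left out. Let $\fa\subseteq\cO(\Fl(N))$ be the
annihilator of the cotangent space of $N/H_{t-1}$ along the identity.
Define $M_m(N)$ to be the quotient of $\cO(\Fl(N))$ by $\fa^m$ and by the
images of the rings $\cO(\Fl_{\widehat{i}}(N))$. This depends only on the
group scheme $N$, and commutes with base change. We have $M_m(G[p])=M_m$.

\begin{lemma}\label{lemma:top}
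There is a natural isomorphism $H^tK(N)\approx M_m(N)\otimes_R\cM(N)$.
\end{lemma}
\begin{proof}
A chain of length $t$ in $N$ is a complete flag, so
$K^t(N)=\cO(\Fl(N))\otimes_R\cM(N)$ is the last non-zero term. A chain of
length $t-1$ leaves out exactly one $H_i$. If $i<t$, the corresponding
component of $d$ is pullback along $\Fl(N)\ra\Fl_{\widehat{i}}(N)$. If
$i=t$, it is the transition map $\cM(H_{t-1})\ra\cM(N)$ over $\Fl(N)$,
whose image is $\fa^m\cM(N)$.
\end{proof}

Multiplication by $p$ identifies $G/G[p]$ with $G$, so
$\cM(G[p])\approx\omega^{-m}$. Combining \eqref{lemma:top} with
\eqref{prop:reduction} gives the following.

\begin{cor}\label{cor:ext-n}
There is an isomorphism
$\Ext^n_\Gamma(\omega^m,\nul)\otimes_{E_0}\omega^m\approx M_m$, natural
in the pair $(k,G_0)$.
\end{cor}

\begin{proof}[Proof of Theorem C]
(1) Top cohomology commutes with base change. So \eqref{cor:stratum} and
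\eqref{lemma:top} show that $M_m\otimes_{E_0}R$ is a sum of $r_t$ copies
of $M_m(N^0)$. The identity component of $G[p^\infty]_R$ is a
one-dimensional formal group with $p$-torsion $N^0$, whose special fiber
has height $t$. It is therefore pulled back from a universal deformation
of height $t$, and $M_m(N^0)$ is the base change of the module $M_m$ for
that deformation.

(2) Since $b_n$ divides $p$ in $A$, the element $p^m$ kills $M_m$. Let
$R$ be a complete discrete valuation ring with uniformizer $p$ and
algebraically closed residue field, which is faithfully flat over
$(E_0)_{(p)}$. It has type $1$, so by (1) we have
$M_m\otimes_{E_0}R\approx(R/p^m)^{r_1}$, where $r_1>0$. An element of
$E_0$ which kills $M_m$ thus lies in $E_0\cap p^mR=(p^m)$.

(3) Let $\fp$ be a prime of type $t$. If $\fp\neq I_t$, then
$\hgt\fp>t$, and $\fp$ is not associated to $M_m$ by
\eqref{lemma:acyclicity} and \eqref{eq:fiber-vanishing}. Neither is
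$I_0=0$, by (2). So let $\fp=I_t$ with $t\geq1$, and let $\kappa$ be an
algebraic closure of $\kappa(\fp)$. By \eqref{lemma:acyclicity} and
\eqref{cor:stratum}, $I_t$ is associated to $M_m$ if and only if
$H^0K(N^0)\neq0$, where $N^0$ is the identity component of
$G[p]_\kappa$.

Now $K^0(N^0)$ is one-dimensional. The differential is zero on it exactly
when, on each scheme of non-trivial subgroups $H\subseteq N^0$, the
annihilator of the cotangent space of $H$ has vanishing $m$th power. This
condition depends only on $N^0$, which is the $p$-torsion of a formal
group of height $t$ over $\kappa$. Let $A_S'$ be the flag rings for the
universal deformation of that group, and let $\bar A_S$ be their fibers
at the closed point of the base. The condition is then that
\[
f_{0,s}'(0)^m=0\quad\text{in }\bar A_{\{s\}},\qquad s=1,\dots,t.
\]

The local ring $\bar A_{\{1\}}$ has length $1+p+\cdots+p^{t-1}$, the
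number of lines in $\F_p^t$. Its maximal ideal is generated by $b_1$, by
\eqref{rem:frobenius-divisor}. So the condition for $s=1$ says that
$m\geq1+p+\cdots+p^{t-1}$. It implies the conditions for $s>1$. Indeed,
$A'_{\{s\}}\ra A'_{[s]}$ is a finite map of regular local rings of the
same dimension, so it makes the target a free module. Hence
$\bar A_{\{s\}}\ra\bar A_{[s]}$ is injective, and it sends $f_{0,s}'(0)$
to $b_1\cdots b_s$.
\end{proof}

\section{The Bousfield--Kuhn functor on spheres}
\label{sec:spheres}

We now take $k=\F_{p^n}$, and let $G_0$ be the Honda formal group.

\subsection{The Behrens--Rezk spectral sequence}

Let $\Delta^q$ be the ring of power operations which acts on
indecomposables in cohomological degree $q$. Let $\bar E_t$ denote $E_t$,
regarded as a $\Delta^q$-module on which operations of positive weight
act by zero.

\begin{thm}[Behrens--Rezk, {\cite[\S\S8--9]{BR20}}]\label{thm:BR}
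Let $q$ be odd. Applying $\cE{*}\Phi$ to the Goodwillie tower of the
identity functor at $S^q$ gives a spectral sequence, concentrated in
$0\leq s\leq n$, of the form
\[
E_2^{s,t}=\Ext^s_{\Delta^q}(\tilde{E}^qS^q,\bar E_t)\Longrightarrow
\cE{q+t-s}\Phi S^q.
\]
\end{thm}

To apply Theorem B we have to move from degree $q$ to degree $0$. The
treatment of gradings in \cite[\S7]{Rez09} does this for us; compare
\cite[Example 2.13]{Rez13}.

\begin{lemma}\label{lemma:regrading}
For $q=2m+1$, we have
$E_2^{s,t}\approx\Ext^s_\Gamma(\omega^m,\nul)\otimes_{E_0}\omega^m
\otimes_{E_0}E_t$.
\end{lemma}
\begin{proof}
Let $\Gamma^j$ be the ring of additive operations in cohomological degree
$j$, so that $\Gamma^0=\Gamma$. The following facts are proved in
\cite[\S7]{Rez09}. In odd degrees the primitive operations map
isomorphically to the indecomposable ones, so that
$\Delta^q\approx\Gamma^q$. Suspension gives an isomorphism
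$\Gamma^{2m+1}\ra\Gamma^{2m}$, under which $\tilde{E}^{2m+1}S^{2m+1}$
corresponds to $\tilde{E}^{2m}S^{2m}$. Finally, tensoring with
$\pi_{-2m}E$ is an equivalence from $\Gamma$-modules to
$\Gamma^{2m}$-modules, and it takes $\omega^m=\tilde{E}^0S^{2m}$ to
$\tilde{E}^{2m}S^{2m}$.

All of these respect weights. So $\bar E_t$ corresponds to the
$E_0$-module $\omega^m\otimes E_t$, with operations of positive weight
acting by zero.
\end{proof}

\begin{proof}[Proof of Theorem A]
By \eqref{lemma:regrading}, Theorem B, and \eqref{cor:ext-n}, we have
\[
E_2^{s,t}=0\quad\text{for }s\neq n,\qquad
E_2^{n,t}\approx M_m\otimes_{E_0}E_t.
\]
So the spectral sequence collapses with no extension problems, and
\[
\cE{2m+1-n+t}\Phi S^{2m+1}\approx M_m\otimes_{E_0}E_t.
\]
This is zero for odd $t$. The spectral sequence comes from a tower of
spectra which does not involve $E$, and each of our identifications is
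natural in $(k,G_0)$. So the isomorphism is $\Gn$-equivariant.
\end{proof}

\begin{rem}
Equivalently, the $E$-homology groups of the $n+1$ layers of the
Goodwillie tower, with the maps between them induced by the attaching
maps, form a free resolution of $M_m\otimes E_*$. For $m=0$ we have
$M_0=0$, as we must, since $\Phi S^1$ is contractible.
\end{rem}

\subsection{Consequences}

\begin{cor}
Let $m\geq1$. The identity maps of $\Phi S^{2m+1}$ and of
$L_{K(n)}\Phi S^{2m+1}$ are not killed by $p^{m-1}$. If $p$ is odd, they
have order exactly $p^m$.
\end{cor}
\begin{proof}
The first statement follows from Theorem A and Theorem C(2). For odd $p$,
the $p^m$th power map on $\Omega^{2m}(S^{2m+1}\langle2m+1\rangle)$ is
$p$-locally null \cite{CMN79,Nei81}. The functor $\Phi$ does not see
connected covers, commutes with loops, and takes this power map to
multiplication by $p^m$.
\end{proof}

\begin{cor}
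Let $X_0=*$, and suppose given fiber sequences
$X_{i-1}\ra X_i\ra S^{2m_i+1}$ for $i=1,\dots,r$. Then $\cE{*}\Phi X_r$
is concentrated in degrees congruent to $n+1$ modulo $2$. In each such
degree it has a filtration by $E_0$-submodules with quotients
$M_{m_1},\dots,M_{m_r}$. In particular, this applies to $SU(r+1)$ and to
$Sp(r)$.
\end{cor}
\begin{proof}
The functor $\Phi$ preserves fiber sequences. By induction on $i$ and
Theorem A, the connecting maps in the resulting long exact sequences
vanish for reasons of parity.
\end{proof}

For odd $p$, Theorem A also determines the $E$-homology of $\Phi S^{2m}$,
by means of the $p$-local splitting
$\Omega S^{2m}\simeq S^{2m-1}\times\Omega S^{4m-1}$.

\begin{cor}
Suppose that $p$ is odd and $2p-2>n^2$. Given $i\in\Z$, let $s$ be the
integer with $0\leq s<2p-2$ and $i+s\equiv0\bmod 2p-2$. Then
\[
\pi_{2m+1-n+i}\,L_{K(n)}\Phi S^{2m+1}\approx
H^s_c(\Gn;M_m\otimes_{E_0}E_{i+s}).
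\]
\end{cor}
\begin{proof}
Since $M_m$ is finitely generated, the $K(n)$-local $E$-based Adams
spectral sequence \cite{DH04,BH16} takes the form
\[
H^s_c(\Gn;M_m\otimes_{E_0}E_t)\Longrightarrow
\pi_{2m+1-n+t-s}\,L_{K(n)}\Phi S^{2m+1}.
\]
Our hypothesis implies that $p-1>n$, so that $\Gn$ has $p$-cohomological
dimension $n^2$. The central subgroup $\F_p^\times\subset\Gn$ acts
trivially on $A$, because its elements preserve every subgroup of $G$. It
acts on $E_{2j}$ by the $j$th power of a faithful character. So the
$E_2$-term vanishes unless $0\leq s\leq n^2$ and $2p-2$ divides $t$. As
$n^2<2p-2$, there is no room for differentials, and each total degree
contains at most one non-zero group.
\end{proof}

\end{document}
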